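\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{mainprop}[maintheorem]{Proposition}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

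\title[Mapping content and factorization in all dimensions]{Mapping content, factorization, and $C^1$ approximation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
David and Schul showed that a Lipschitz map on a cube has small $(2,m)$-mapping content exactly when it is close to factoring through a tree. They left open the case of $(n,m)$-mapping content with $n\geq 3$. We prove such a theorem for every $n$. Trees are replaced by geodesic spaces made of countably many Lipschitz $(n-1)$-cubes and a purely $1$-unrectifiable set. We also show that every Lipschitz map of a cube into $\RR^N$ with derivative of rank at most $k$ is a uniform limit of $C^1$ maps of rank at most $k$, which is known to be false with $C^2$ in place of $C^1$. Neither approximation increases the Lipschitz constant. The main tool is an almost $1$-Lipschitz change of variables whose derivative is small over a prescribed set of small measure.
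\end{abstract}

\maketitle

\section{Introduction}

This paper is about Lipschitz maps from a Euclidean cube to a metric space whose derivatives degenerate almost everywhere. Say that such a map has \emph{rank at most $k$} if its (metric) derivative has rank at most $k$ at almost every point. We begin with two informal questions.

The obvious way to produce a map of rank at most $k$ is to pass through a $k$-dimensional space.

\begin{question}\label{q:1}
Is every Lipschitz map of rank at most $k$ close to one that factors through a space which is, in some geometric sense, $k$-dimensional?
\end{question}

The image of the map need not be such a space: Kaufman \cite{Ka} constructed a $C^1$ map of rank at most $1$ from a cube onto a square. The second question arises because convolution does not respect a bound on the rank.

\begin{question}\label{q:2}
Can a Lipschitz map of rank at most $k$ into $\RR^N$ be approximated by continuously differentiable maps of rank at most $k$?
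\end{question}

For $k=1$, both questions have been answered by means of metric trees \cite{WY,EH,GH2}. We answer both affirmatively for all $k$.

The quantitative form of the rank condition is due to Azzam and Schul. It governs the quantitative implicit function theorems of \cite{AS,DS1}. Throughout, $n\geq1$ and $m\geq 0$ are integers, $d=n+m$, $k=n-1$, and $Q_0=[0,1]^d$.

\begin{definition}
The \emph{$(n,m)$-mapping content} of $f\colon Q_0\to X$ is
$$\HH^{n,m}_\infty(f,Q_0)=\inf\sum_i \HH^n_\infty(f(Q_i))\,\mathrm{side}(Q_i)^m.$$
Here $\HH^n_\infty$ is Hausdorff content and $\{Q_i\}$ ranges over the covers of $Q_0$ by dyadic subcubes with disjoint interiors.

We say that $f$ \emph{factors through} a metric space $T$ if $f=h\circ q$ with $q\colon Q_0\to T$ and $h\colon T\to X$ Lipschitz. We add \emph{by $1$-Lipschitz maps} if $q$ and $h$ are $1$-Lipschitz.
\end{definition}

The following two results are our starting point.

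\begin{theorem}[Esmayli--Haj\l asz {\cite[Theorems 1.1 and 1.3]{EH}}]\label{thm:EH}
A Lipschitz map $f$ from $Q_0$ to a metric space has $\HH^{n,m}_\infty(f,Q_0)=0$ if and only if it has rank at most $n-1$. For $n=2$, this holds if and only if $f$ factors through a metric tree.
\end{theorem}

\begin{theorem}[David--Schul {\cite[Theorem B]{DS2}}]\label{thm:DS}
Given $\epsilon>0$, there is $\delta=\delta(\epsilon,n,m)>0$ such that the following hold for all $1$-Lipschitz $f\colon Q_0\to\ell^\infty$. If $\HH^{n,m}_\infty(f,Q_0)<\delta$, then $f$ is uniformly $\epsilon$-close to a $1$-Lipschitz map of zero $(n,m)$-mapping content. If $f$ is uniformly $\delta$-close to such a map, then $\HH^{n,m}_\infty(f,Q_0)<\epsilon$.
\end{theorem}

Together these give the main theorem of \cite{DS2}: small $(2,m)$-mapping content means closeness to a map that factors through a tree. Finding a counterpart for $n\geq3$ is left open there; see also \cite[Section 1.4]{DS1}.

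The difficulty is topological. There are homotopically non-trivial Lipschitz maps $S^5\to S^4$ of rank at most $3$ \cite{WY,GHP}. A map from a $3$-dimensional compactum to $S^4$ can be perturbed so as to omit a given point, so these examples are not close to any map that factors through a space of topological dimension $3$. We use instead a metric notion of dimension, modeled on the division of a compact tree into countably many segments and a set of leaves.

\begin{definition}
A subset $A$ of a metric space is \emph{purely $j$-unrectifiable} if every Lipschitz map from a subset of $\RR^j$ into $A$ has $\HH^j$-null image. A metric space is \emph{$k$-skeletal} if it is compact and geodesic, and is the union of countably many Lipschitz images of $[0,1]^k$ and a purely $1$-unrectifiable set.
\end{definition}

Thus a $k$-skeletal space has a countable $k$-dimensional skeleton that carries all the length of every rectifiable curve. Such a space is purely $(k+1)$-unrectifiable (Lemma \ref{lem:unrect}). Our main result answers Question \ref{q:1}.

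\begin{maintheorem}\label{thm:main}
Let $f\colon Q_0\to X$ be a $1$-Lipschitz map into a metric space. The following are equivalent.
\begin{enumerate}[(a)]
\item $\HH^{n,m}_\infty(f,Q_0)=0$.
\item For every $\epsilon>0$ there is a continuous $\phi\colon Q_0\to Q_0$ with $|\phi-\id|<\epsilon$ such that $f\circ\phi$ factors through an $(n-1)$-skeletal space by $1$-Lipschitz maps.
\item $f$ is a uniform limit of maps that factor through purely $n$-unrectifiable spaces by $1$-Lipschitz maps.
\end{enumerate}
\end{maintheorem}

By \cite[Theorem 5]{WY}, a Lipschitz map from $Q_0$ to a purely $2$-unrectifiable space factors through a tree. The next statement is therefore an extension of the main theorem of \cite{DS2} to all $n$.

\begin{maincor}\label{cor:quant}
Given $\epsilon>0$, there is $\delta=\delta(\epsilon,n,m)>0$ such that the following hold for all $1$-Lipschitz $f\colon Q_0\to\ell^\infty$. If $\HH^{n,m}_\infty(f,Q_0)<\delta$, then $f$ is uniformly $\epsilon$-close to a map that factors through an $(n-1)$-skeletal space by $1$-Lipschitz maps. If $f$ is uniformly $\delta$-close to such a map, then $\HH^{n,m}_\infty(f,Q_0)<\epsilon$.
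\end{maincor}

The number $\delta$ comes from the compactness argument behind Theorem \ref{thm:DS}, and we do not obtain an effective bound for it.

When $n\leq2$ or $m=0$, a map of zero mapping content itself factors through a purely $n$-unrectifiable space, namely a tree or its own image. In every other case the approximation in Theorem \ref{thm:main} is needed.

\begin{mainprop}\label{prop:sharp}
If $n\geq3$ and $m\geq1$, there is a Lipschitz map $f\colon Q_0\to[0,1]^n$ with $\HH^{n,m}_\infty(f,Q_0)=0$ that factors through no purely $n$-unrectifiable space.
\end{mainprop}

\subsection{Approximation of low-rank maps: ``Kaufman maps''}
One motivation given in \cite{DS2} is to decide whether constructions like Kaufman's account for all maps of small mapping content. The $C^1$ examples of \cite{Ka,GH1,GHP} have low rank for a visible reason: they take values in flat pieces of low dimension, except on a closed set where the derivative vanishes. We make this into a definition.

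\begin{definition}
Let $V$ be a Banach space. A $C^1$ map $g\colon\RR^d\to V$ is a \emph{Kaufman map of type $k$} if there is a compact set $S$ of measure zero such that $Dg=0$ on $S$, $g$ is $C^\infty$ off $S$, and $g$ sends each component of $\RR^d\setminus S$ into an affine plane of dimension at most $k$.
\end{definition}

The derivative of such a map has rank at most $k$ at every point. Up to uniform approximation, there are no other maps of low rank.

\begin{maintheorem}\label{thm:C1}
Let $V$ be $\ell^\infty$ or a finite-dimensional normed space. Every $1$-Lipschitz map $f\colon Q_0\to V$ of rank at most $k$ is a uniform limit on $Q_0$ of $1$-Lipschitz Kaufman maps of type $k$.
\end{maintheorem}

This answers Question \ref{q:2}. It also shows that Corollary \ref{cor:quant} remains true with $1$-Lipschitz Kaufman maps of type $n-1$ as the approximating maps.

Ga\l\k{e}ski conjectured that $C^1$ maps of rank at most $k$ can be approximated by $C^\infty$ maps of rank at most $k$; see \cite{GH2}. Goldstein and Haj\l asz proved this for $k=1$ on simply connected domains, even for Lipschitz maps \cite{GH2}. They also showed that approximation by $C^2$ maps is impossible in general, already for $d=5$ and $k=3$ \cite{GH1}. So $C^1$ cannot be improved to $C^2$ in Theorem \ref{thm:C1}.

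Passing from the Lipschitz examples of \cite{WY} to the $C^1$ examples of \cite{GHP} required a new construction. It is now automatic.

\begin{corollary}\label{cor:homotopy}
Every Lipschitz map of rank at most $k$ from $S^d$ to a closed smooth manifold is homotopic to a $C^1$ map of rank at most $k$.
\end{corollary}

\subsection{An additional result: flattening a set of small measure}
At small scales, a Lipschitz map has nearly constant derivative outside a set of small measure. That set may be dense, and it obstructs any argument that has to control Lipschitz constants. The following theorem removes the obstruction. We write
$$\|E\|=\sup_{x\in\RR^d}|E\cap B(x,1)|,$$
and $\Lip\phi(x)$ for the pointwise Lipschitz constant of $\phi$ at $x$.

\begin{maintheorem}\label{thm:flat}
For all $d\geq1$ and $\epsilon>0$ there is $\eta>0$ with the following property. If $E\subseteq\RR^d$ is open and $\|E\|<\eta$, then there is a $(1+\epsilon)$-Lipschitz map $\phi\colon\RR^d\to\RR^d$ such that $|\phi-\id|\leq\epsilon$ and
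$$\Lip\phi\leq\epsilon\quad\text{on }\phi^{-1}(E).$$
\end{maintheorem}

The derivative is small in \emph{all} directions, and it is small on the \emph{preimage} of $E$. In this respect Theorem \ref{thm:flat} is a relative of Guth's sponge problem \cite{Gu} on expanding embeddings of sets of small volume, although our $\phi$ need not be injective.

The proof starts from a vector field that stretches a given set in at least one direction (Section \ref{sec:field}). That step belongs to the circle of ideas around the structure of null sets \cite{ACP} and Laczkovich's problem, which G\'asp\'ar \cite{Ga} recently solved using proximal maps. The gradient map that we use is of the kind studied by Gozlan and Juillet \cite{GJ}. We include a short proof of this step and claim no novelty for it. Section \ref{sec:flat} passes from one direction to all directions by induction on $d$, with a corrugation in the spirit of Nash and Kuiper.

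In Section \ref{sec:conc} we collapse a low-rank map along the kernel of its derivative, use Theorem \ref{thm:flat} to restore the Lipschitz constant, and iterate. The local projections used there are similar to those of Bate \cite{Ba}. Section \ref{sec:proofs} contains the proofs of the main theorems. The argument for pure $1$-unrectifiability in that section follows the use of locally flat functions in \cite{AGPP}. Proposition \ref{prop:sharp} is proved in Section \ref{sec:example} by modifying the self-similar construction of \cite{WY}.

\section{Preliminaries}

\subsection{Notation}
Lebesgue measure is denoted by $|\cdot|$, and $N_r(A)$ is the open $r$-neighborhood of $A$. Cutoff functions take values in $[0,1]$. For $f\colon\RR^d\to X$, put
$$\Lip f(x)=\limsup_{y\to x}\frac{d_X(f(x),f(y))}{|x-y|}.$$
The inequality $\Lip(f\circ\phi)(x)\leq\Lip f(\phi(x))\Lip\phi(x)$ holds at every point, for all Lipschitz $f$ and $\phi$. A Lipschitz map has $\Lip f\leq L$ on an open set $U$ if and only if it is $L$-Lipschitz on every segment in $U$. For finite-dimensional normed targets, this is equivalent to $\|Df\|\leq L$ a.e.\ in $U$.

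\subsection{Metric derivatives and rank}
We use three results of Kirchheim \cite{Ki} on a Lipschitz map $f$ from a subset of $\RR^j$ to a metric space. First, at a.e.\ $x$ there is a seminorm $\md f(x)$ with
$$d_X(f(y),f(x))=\md f(x)(y-x)+o(|y-x|).$$
Its \emph{rank} is the codimension of its kernel. Second, the image of $f$ is $\HH^j$-null if and only if $\md f$ has rank less than $j$ a.e. Third, if the image is not $\HH^j$-null, then $f$ is bi-Lipschitz on some set of positive measure.

Post-composition with a Lipschitz map clearly preserves the property of having rank at most $k$. So does pre-composition:

\begin{lemma}[{\cite[Proposition 3.16]{EH}}]\label{lem:rank}
Let $\Omega$ and $U$ be open subsets of Euclidean spaces, and let $f\colon\Omega\to X$ and $\phi\colon U\to\Omega$ be Lipschitz. If $f$ has rank at most $k$, then so does $f\circ\phi$.
\end{lemma}

\begin{lemma}\label{lem:unrect}
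An $(n-1)$-skeletal space is purely $n$-unrectifiable. A Lipschitz map from $Q_0$ into a purely $n$-unrectifiable space has rank at most $n-1$.
\end{lemma}
\begin{proof}
Lipschitz images of $[0,1]^{n-1}$ are $\HH^n$-null. By Fubini's theorem, a purely $1$-unrectifiable set contains no bi-Lipschitz copy of a set of positive measure in $\RR^n$. This gives the first assertion.

For the second, restrict the map to the translates of a coordinate $n$-plane. Each restriction has $\HH^n$-null image, so the metric derivative is a.e.\ degenerate on that plane. But a seminorm of rank at least $n$ is a norm on some coordinate $n$-plane.
\end{proof}

\subsection{Deformations}
By Brouwer's theorem, a continuous self-map of $\RR^d$ at bounded distance from the identity is onto.

Let $U\subseteq\RR^d$ be bounded and open. An \emph{$\epsilon$-deformation of $U$} is a Lipschitz map $\phi\colon\RR^d\to\RR^d$ that is the identity outside a compact subset of $U$ and satisfies $\phi(U)\subseteq U$ and $|\phi-\id|\leq\epsilon$. If such a $\phi$ is $\lambda$-Lipschitz and $A\subseteq U$ is Borel, then $U\setminus A\subseteq\phi(U\setminus\phi^{-1}(A))$. Hence
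\begin{equation}\label{eq:volume}
|\phi^{-1}(A)|\leq|A|+(1-\lambda^{-d})|U|.
\end{equation}

\section{A fact about convex functions}\label{sec:field}

\begin{lemma}\label{lem:field}
Let $A\subseteq\RR^d$ be non-empty, bounded and open, and let $B$ be the closed ball about $0$ with $|B|=2|A|$. There is a $1$-Lipschitz map $v\colon\RR^d\to B$ such that $Dv$ is symmetric with $0\leq Dv\leq I$ a.e., and $\tr Dv\geq1$ a.e.\ in $A$.
\end{lemma}
\begin{proof}
Let $\mu$ and $\gamma$ be normalized Lebesgue measure on $A$ and $B$, and let $K=\overline A+B$. By Brenier's theorem \cite{Br}, for each probability measure $\nu$ on $K$ there is a unique continuous convex function $h_\nu$ on $B$ with $h_\nu(0)=0$ and $(\nabla h_\nu)_\#\gamma=\nu$. These functions are uniformly Lipschitz. Uniform convergence of convex functions implies a.e.\ convergence of their gradients. So, by the Arzel\`a--Ascoli theorem and uniqueness, $\nu\mapsto h_\nu$ is continuous from the weak topology to the uniform one.

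Extend $h_\nu$ by $+\infty$ off $B$. Let $v_\nu(z)\in B$ be the minimizer of $y\mapsto h_\nu(y)+\frac12|z-y|^2$. This proximal map is $1$-Lipschitz, is the gradient of a convex function, and satisfies
\begin{equation}\label{eq:prox}
v_\nu(z)=y\iff z-y\in\partial h_\nu(y);
\end{equation}
see \cite{Mo}. For each $z$, the point $v_\nu(z)$ depends continuously on $\nu$. Therefore $\nu\mapsto(\id-v_\nu)_\#\mu$ is a continuous self-map of the probability measures on $K$. By the Schauder--Tychonoff theorem it has a fixed point $\nu$. Write $h=h_\nu$, $v=v_\nu$ and $c=\id-v$, so that
$$c_\#\mu=\nu=(\nabla h)_\#\gamma.$$

Let $A'\subseteq A$ be a compact set of points at which $Dc$ exists and is invertible. Suppose that $z\in A'$ and $\nabla h(y)=c(z)$. The set $\{y':c(z)\in\partial h(y')\}$ is convex and contains both $y$ and $v(z)$. By \eqref{eq:prox}, $c$ is constant on the segment from $v(z)+c(z)=z$ to $y+c(z)$. Since $Dc(z)$ is invertible, $y=v(z)$. It follows that
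$$\mu(A')\leq\nu(c(A'))=\gamma(\{\nabla h\in c(A')\})\leq\gamma(v(A'))\leq\frac{|A'|}{|B|}=\frac{\mu(A')}2 .$$
Thus $|A'|=0$, and $1$ is an eigenvalue of $Dv$ a.e.\ in $A$.
\end{proof}

\section{Flattening a set of small measure}\label{sec:flat}

We prove Theorem \ref{thm:flat} by induction. In the first two subsections we fix $d\geq1$ and, if $d\geq2$, assume the theorem in dimension $d-1$.

\subsection{A local construction}
We first solve a bounded version of the problem, in which the derivative is allowed to be large in one direction $e$.

\begin{lemma}\label{lem:local}
For each $\epsilon\in(0,1)$ there is $M\geq1$ such that for all $R\geq 1$ and $\beta>0$ there is $\eta>0$ with the following property. Let $e\in\RR^d$ be a unit vector, and let $A,E\subseteq B(0,R)$ be open with $|E|<\eta$. Then there is an $M$-Lipschitz map $\Phi\colon\RR^d\to\RR^d$ such that
\begin{enumerate}[(a)]
\item $|\Phi-\id|\leq1/4$, and $\Phi=\id$ outside $N_{1/2}(A)$;
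\item $|D\Phi\,\xi|\leq(1+\epsilon)|\xi|+M|e\cdot\xi|$ for all $\xi$, a.e.\ in $\RR^d$;
\item $|D\Phi\,\xi|\leq\epsilon|\xi|+M|e\cdot\xi|$ for all $\xi$, a.e.\ in $\Phi^{-1}(A\cap E)$;
\item $|\Phi^{-1}(E)|<\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $d=1$ take $\Phi=\id$. Let $d\geq2$ and $t=\epsilon/(100d)$, and write points as $z=(x,y)\in\RR^{d-1}\times\RR$.

\emph{Step 1: a corrugation.} Let $J=\{u\in\RR:\dist(u,\ZZ)<2\theta\}$. For a small $\theta=\theta(t,d)\in(0,1/4)$, the inductive hypothesis applies to $\{x:x_1\in J\}$. It gives a $(1+t)$-Lipschitz map $\alpha$ of $\RR^{d-1}$ such that $|\alpha-\id|\leq t$, and $\Lip\alpha\leq t$ wherever $\alpha_1\in J$.

Let $\sigma\colon\RR\to\RR$ be the continuous function that, for each $j\in\ZZ$, equals $j$ on $[j+\theta,j+1]$ and is affine on $[j,j+\theta]$. It is $\theta^{-1}$-Lipschitz, satisfies $|\sigma-\id|\leq1$, and is a constant integer near each point outside $J$. Put $s=t\theta$ and define
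$$\Gamma(x,y)=\big(x+\alpha(p)-p,\ s\,\sigma(\alpha_1(p))\big),\qquad p=(y/s,x_2,\dots,x_{d-1}).$$
Then $|\Gamma-\id|\leq t+s(1+t)\leq 3t$, and the Lipschitz constant of $\Gamma$ is bounded in terms of $\epsilon$ and $d$.

Call the hyperplanes $\{y/s-x_1=c\}$, $c\in\RR$, \emph{leaves}. After a rotation, we may assume that $e$ is normal to them. On a leaf we have $p=x+ce_1$. There $\Gamma$ is the composition of the $1$-Lipschitz map $p$, the map $\alpha$, and the $(1+t)$-Lipschitz map $q\mapsto(q-ce_1,s\sigma(q_1))$. So $\Gamma$ is $(1+t)^2$-Lipschitz on each leaf. Moreover, according as $\alpha_1(p(z))$ lies in $J$ or not, each point $z$ satisfies one of the following:
\begin{enumerate}[(i)]
\item the restriction of $\Gamma$ to the leaf through $z$ has pointwise Lipschitz constant at most $t(1+t)$ at $z$;
\item $\Gamma$ maps a neighborhood of $z$ into a hyperplane $\{y=sj\}$ with $j\in\ZZ$.
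\end{enumerate}

Let $\zeta$ be an $8$-Lipschitz cutoff, equal to $1$ on $N_{1/8}(A)$ and to $0$ off $N_{1/4}(A)$. Put
$$\Gamma'=\id+\zeta(\Gamma-\id),\qquad \Gamma_a(z)=\Gamma'(z-a)+a,$$
where $a=(a',b)\in[0,s]^{d-1}\times[0,s]$ will be chosen below. Note that $|a|\leq1/100$. These maps are $(1+27t)$-Lipschitz on each leaf.

\emph{Step 2: flattening on the horizontal hyperplanes.} Let $E_y=\{x:(x,y)\in E\}$, let $B'=B(0,R+1)$, and let $\pi(x,y)=y$. Constants $C$ depend only on $\epsilon$, $d$ and $R$. By averaging over $[0,s]$, choose $b$ so that
\begin{equation}\label{eq:b}
\sum_{j\in\ZZ}|E_{b+sj}|+\int_{B'}|E_{b+\pi(\Gamma'(z))}|\,dz\leq C\eta.
\end{equation}
Let $t'\in(0,t]$. If $\eta$ is small in terms of $t'$ and $C$, the inductive hypothesis applies to the open set $E^*=\bigcup_jE_{b+sj}$. It gives a $(1+t')$-Lipschitz map $\chi$ of $\RR^{d-1}$ with $|\chi-\id|\leq t'$ and $\Lip\chi\leq t'$ on $\chi^{-1}(E^*)$. The map
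$$\Xi(x,y)=\big(x+\zeta(x,y)(\chi(x)-x),\,y\big)$$
is $(1+9t')$-Lipschitz. Set $\Phi=\Xi\circ\Gamma_a$.

Then $\Phi$ is $M$-Lipschitz with $M=M(\epsilon,d)$, and $|\Phi-\id|\leq4t$. Property (a) follows. Since $\Phi$ is $(1+\epsilon)$-Lipschitz on leaves, (b) holds as well.

Suppose that $\Phi(z)\in A\cap E$. Then $z-a$ and $\Gamma_a(z)$ lie in $N_{1/8}(A)$, where $\zeta=1$. If $z-a$ satisfies (i), the pointwise Lipschitz constant of $\Phi$ along the leaf at $z$ is at most $2t$. If it satisfies (ii), then $\Gamma_a$ maps a neighborhood of $z$ into a hyperplane $\{y=b+sj\}$. Writing $\Gamma_a(z)=(x',b+sj)$, we have $\chi(x')\in E_{b+sj}\subseteq E^*$. So $\Lip\chi(x')\leq t'$, and the same bound holds. This proves (c).

\emph{Step 3: the measure of the preimage.} Let $E'=\Xi^{-1}(E)$. Applying \eqref{eq:volume} in each horizontal hyperplane gives $|E'_y|\leq|E_y|+Ct'$. Also,
$$|\Phi^{-1}(E)|=|\{z\in B':\Gamma'(z)+a\in E'\}|.$$
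The set $E'$ does not depend on $a'$. By \eqref{eq:b}, the average of the last expression over $a'\in[0,s]^{d-1}$ is at most
$$s^{1-d}\int_{B'}|E'_{b+\pi(\Gamma'(z))}|\,dz\leq C(\eta+t').$$
Taking first $t'$ and then $\eta$ small, we obtain (d) for some $a'$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:flat}}
It is convenient to work with sequences. In this subsection all sets and maps depend on a suppressed index $\nu\to\infty$, and all assertions are made for large $\nu$. ``Fixed'' means independent of $\nu$. The estimates $o(\cdot)$ and $O(\cdot)$ are uniform in all points and all other indices.

Let $E\subseteq\RR^d$ be open. A function $r\colon\RR^d\to[0,\infty)$ is a \emph{gauge} for $E$ if
\begin{enumerate}
\item[(G1)] $r$ is $o(1)$-Lipschitz and $\|\{r>0\}\|=o(1)$;
\item[(G2)] for each fixed $C$, we have $|E\cap B(x,Cr(x))|=o(r(x)^d)$ on $\{r>0\}$.
\end{enumerate}
By (G1), $r=o(1)$, and $r(x')=(1+o(1))r(x)$ whenever $|x'-x|=O(r(x))$.

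A family of open sets $A_i$ is \emph{scattered} for $r$ if there are a fixed $c>0$ and points $x_i\in A_i$ such that $r_i:=r(x_i)>0$, $\diam A_i=O(r_i)$, and the sets $N_{cr_i}(A_i)$ are pairwise disjoint.

\begin{lemma}\label{lem:color}
Let $r$ be a gauge for $E$, let $\{A_i\}$ be scattered for $r$, and fix $t\in(0,1)$. There is a $(1+t)$-Lipschitz map $\phi$ of $\RR^d$ with $|\phi-\id|=o(1)$ and
$$\Lip\phi\leq t\quad\text{on }\phi^{-1}\Big(E\cap\bigcup_iA_i\Big).$$
Moreover, $r\circ\phi$ is a gauge for $\phi^{-1}(E)$, and the preimage under $\phi$ of any family scattered for $r$ is scattered for $r\circ\phi$.
\end{lemma}
\begin{proof}
\emph{Step 1: a direction for each $A_i$.} Let $\Omega=\{r>0\}$. Fix a uniformly Lipschitz partition of unity $\{\omega_j\}$ subordinate to a cover of $\RR^d$ by open unit balls $B_j$ of bounded overlap. Let $v_j$ be given by Lemma \ref{lem:field} for $\Omega\cap B_j$, with $v_j=0$ if this set is empty. Put $v=\sum\omega_jv_j$ and $H=\sum\omega_jDv_j$. By (G1), $|v_j|=o(1)$. So $|v|=o(1)$ and $Dv=H+o(1)$ a.e. After a change on a null set, $H$ is a Borel field of symmetric matrices with $0\leq H\leq I$ everywhere and $\tr H\geq1$ on $\Omega$.

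Let $\ell=\Lambda r$, where $\Lambda\to\infty$ so slowly that $\ell$ is $o(1)$-Lipschitz. With $B$ the unit ball, define
$$w(x)=\frac1{|B|}\int_Bv(x+\ell(x)z)\,dz,\qquad \bar H(x)=\frac1{|B|}\int_BH(x+\ell(x)z)\,dz.$$
Each map $x\mapsto x+\ell(x)z$ is bi-Lipschitz with derivative $I+o(1)$. Hence $w$ is Lipschitz, $|w|=o(1)$, and $Dw=\bar H+o(1)$ a.e. Clearly $0\leq\bar H\leq I$.

If $x\in\Omega$, then $B(x,\ell(x))\subseteq\Omega$, and so $\tr\bar H(x)\geq1$. If also $|x'-x|=O(r(x))$, then the balls $B(x,\ell(x))$ and $B(x',\ell(x'))$ differ by a set of relative measure $o(1)$. In that case $\bar H(x')=\bar H(x)+o(1)$.

Let $O_i=N_{cr_i}(A_i)$, a subset of $\Omega$. We have shown that $\bar H(x_i)$ has a unit eigenvector $e_i$ with eigenvalue at least $1/d$, and that
\begin{equation}\label{eq:Dw}
Dw=\bar H(x_i)+o(1)\quad\text{a.e.\ in }O_i.
\end{equation}

\emph{Step 2: the map.} Apply Lemma \ref{lem:local}, with $\epsilon=t/3$, to $e_i$, $A_i$ and $E\cap O_i$, taking $x_i$ as the origin and $cr_i$ as the unit of length. The radius $R$ is fixed, and by (G2) we may let $\beta\to0$ slowly. We obtain maps $\Phi_i$ with a fixed Lipschitz bound $M$. Each $\Phi_i$ sends $O_i$ into itself, is the identity elsewhere, and satisfies
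\begin{equation}\label{eq:small}
|\Phi_i^{-1}(E)\cap O_i|=o(r_i^d).
\end{equation}
Let $\Phi=\id+\sum_i(\Phi_i-\id)$. The finite partial sums are $M$-Lipschitz, hence so is $\Phi$. Off $\bigcup O_i$ we have $D\Phi=I$ a.e.

Put $K=3dM/t$ and $\psi=\id+Kw$. Then $\xi\cdot D\psi\,\xi\geq(1-o(1))|\xi|^2$ a.e. Therefore $\psi$ is an $O(1)$-Lipschitz homeomorphism of $\RR^d$ whose inverse is $(1+o(1))$-Lipschitz. By \eqref{eq:Dw}, a.e.\ in $O_i$ we have
$$|D\psi\,\xi|\geq|e_i\cdot D\psi\,\xi|\geq\frac{3M}t|e_i\cdot\xi|-o(1)|\xi|.$$
Let $\phi=\Phi\circ\psi^{-1}$. Parts (b) and (c) of Lemma \ref{lem:local} now give $\|D\phi\|\leq1+2t/3+o(1)$ a.e., and $\|D\phi\|\leq2t/3+o(1)$ a.e.\ in the open set $\phi^{-1}(E\cap\bigcup A_i)$. Also $|\phi-\id|=o(1)$. This proves the first assertion.

\emph{Step 3: the new gauge.} Since $|\Phi(x)-x|=O(r(x))$, we have $r\circ\Phi=(1+o(1))r$. Hence $\{r\circ\phi>0\}=\psi(\Omega)$, and $r\circ\phi$ satisfies (G1).

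For fixed $C$, a ball $B(x,Cr(x))$ meets $O(1)$ of the disjoint sets $O_i$, and these have $r_i=(1+o(1))r(x)$. By \eqref{eq:small}, condition (G2) holds for $r$ and $\Phi^{-1}(E)$. Applying the uniformly bi-Lipschitz map $\psi$, we get (G2) for $r\circ\phi$ and $\phi^{-1}(E)$.

Finally, let $\{A_j'\}$ be scattered for $r$, with data $c',x_j',r_j'$. As $\phi$ is onto, we can choose new base points in $\phi^{-1}(x_j')$. The set $\Phi^{-1}(A_j')$ has diameter $O(r_j')$, and hence so does $\phi^{-1}(A_j')$. Since $\phi$ is $2$-Lipschitz, the $(c'r_j'/2)$-neighborhoods of the sets $\phi^{-1}(A_j')$ are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
If the theorem fails for some $\epsilon$, there is a sequence of counterexamples $E$ with $0<\|E\|=o(1)$. Let $\tau=\|E\|^{1/2}$. Let $\Omega$ be the union of all open balls $B$ of radius at most $1$ with $|E\cap B|>\tau|B|$. Then $E\subseteq\Omega$, and $\|\Omega\|=O(\tau)$ by the $5r$-covering lemma. Put
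$$r(x)=\tau^{1/(2d)}\dist(x,\RR^d\setminus\Omega).$$
This function satisfies (G1). For $x\in\Omega$, the ball $B=B(x,2\dist(x,\RR^d\setminus\Omega))$ has radius $o(1)$ and is not contained in $\Omega$. So $|E\cap B|\leq\tau|B|=O(\tau^{1/2}r(x)^d)$, which gives (G2).

Cover $\Omega$ by balls $A_i=B(x_i,r(x_i))$, $x_i\in\Omega$, such that the balls $\frac15A_i$ are disjoint. Each $2A_i$ meets a number of the balls $2A_j$ that is bounded in terms of $d$. The cover therefore splits into $p=p(d)$ scattered families.

Fix $t>0$. Apply Lemma \ref{lem:color} to the first family to get $\phi_1$. Pull back $E$, $r$ and the other families by $\phi_1$, apply the lemma to the second family to get $\phi_2$, and so on. The map $\phi=\phi_1\circ\dots\circ\phi_p$ is $(1+t)^p$-Lipschitz and has $|\phi-\id|=o(1)$. If $\phi(x)\in E$, then $\phi(x)$ lies in a ball of some family, and so $\Lip\phi(x)\leq t(1+t)^{p-1}$. For small $t$ this contradicts the choice of $E$.
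\end{proof}

\subsection{Restoring a Lipschitz bound}
We will apply Theorem \ref{thm:flat} in the following form.

\begin{corollary}\label{cor:repair}
Let $U\subseteq\RR^d$ be bounded and open, let $C\subseteq U$ be compact, and let $\Lambda,\epsilon>0$. There is $\eta>0$ with the following property. Let $E\subseteq C$ have $|E|<\eta$. Let $F\colon\RR^d\to X$ be Lipschitz, with $\Lip F\leq\Lambda$ on $U$ and $\Lip F\leq L\leq\Lambda$ on $U\setminus E$. Then there is an $\epsilon$-deformation $\phi$ of $U$ such that
\begin{enumerate}[(a)]
\item $\Lip(F\circ\phi)\leq L+\epsilon$ on $U$;
\item $\Lip(F\circ\phi)\leq\epsilon$ on a neighborhood of $\phi^{-1}(E)$;
\item $|\phi^{-1}(A)|\leq|A|+\epsilon$ for every Borel set $A\subseteq U$.
\end{enumerate}
\end{corollary}
\begin{proof}
Choose $\rho>0$ with $N_{4\rho}(C)\subseteq U$. Let $\zeta$ be a $\rho^{-1}$-Lipschitz cutoff, equal to $1$ on $N_\rho(C)$ and to $0$ off $N_{2\rho}(C)$. Let $0<t<\rho$, and let $\eta$ correspond to $t$ in Theorem \ref{thm:flat}. Apply that theorem to an open set $E^+\supseteq E$ with $|E^+|<\eta$, and call the resulting map $\phi_0$.

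Then $\phi=\id+\zeta(\phi_0-\id)$ is a $(1+t+t/\rho)$-Lipschitz $t$-deformation of $U$. It has $\Lip\phi\leq t$ on the open set $N_\rho(C)\cap\phi_0^{-1}(E^+)$, which contains $\phi^{-1}(E)$. If $t$ is small in terms of $U,\rho,\Lambda,\epsilon$, then (a) and (b) follow from the chain inequality for $\Lip$, and (c) follows from \eqref{eq:volume}.
\end{proof}

\section{Maps of low rank concentrate on $k$-dimensional sets}\label{sec:conc}

The aim of this section is Proposition \ref{prop:limit}, from which both main theorems follow quickly.

\subsection{Collapsing along the kernel}

\begin{lemma}\label{lem:collapse}
Let $f\colon\RR^d\to X$ be Lipschitz of rank at most $k$. Let $W$ be a non-empty bounded open set on which $\Lip f\leq L$, and let $\epsilon>0$. There are an $\epsilon$-deformation $\theta$ of $W$, an open set $G\subseteq W$, and finitely many closed flat discs $D_j\subseteq W$ of dimension at most $k$, such that
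$$\Lip(f\circ\theta)\leq L+\epsilon\ \text{ on }W,\qquad|W\setminus G|<\epsilon,\qquad\theta(G)\subseteq\bigcup_jD_j.$$
If $X$ is a finite-dimensional normed space, we may also arrange that
$$|W\setminus(f\circ\theta)^{-1}(\MM)|<\epsilon$$
for a countable union $\MM$ of embedded $C^1$ submanifolds of $X$ of dimension at most $k$.
\end{lemma}
\begin{proof}
Fix a small $\tau\in(0,1)$, and a countable family of linear subspaces $\Pi\subseteq\RR^d$ that is dense among the subspaces of each dimension $0,\dots,k$. Let $A_\Pi$ be the Borel set of $x\in W$ at which $\md f(x)$ exists, is a norm on $\Pi$, and is at most $\tau^2|\cdot|$ on $\Pi^\perp$. Approximating $(\ker\md f(x))^\perp$, we see that these sets cover almost all of $W$. By the theorems of Lebesgue and Fubini, a.e.\ $x\in A_\Pi$ is a density point both of $A_\Pi$ in $\RR^d$ and of $A_\Pi\cap(x+\Pi)$ in $x+\Pi$.

Let $\pi^\perp$ be the orthogonal projection onto $\Pi^\perp$. Let $\zeta$ equal $1$ on $[0,1-\tau]$ and $0$ on $[1,\infty)$, and be affine in between. Define
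$$\chi_\Pi(z)=z-\zeta(|z|)\pi^\perp z.$$
This map sends the unit ball into itself and is the identity outside it. On the \emph{core} $\{|z|<1-\tau\}$ it is the projection onto $\Pi$. On the shell $\{1-\tau<|z|<1\}$ it is a local diffeomorphism: it preserves the $\Pi$-component, and its derivative along $\Pi^\perp$ is positive definite. Hence the push-forward of Lebesgue measure on the unit ball is absolutely continuous with respect to the sum of the Lebesgue measures of $\RR^d$ and of $\Pi$. In the core and the shell we also have
\begin{equation}\label{eq:kernel}
D\chi_\Pi\,\xi-\xi\in\Pi^\perp,\qquad|D\chi_\Pi\,\xi-\xi|\leq2|\xi|/\tau.
\end{equation}

Let $x$ be a density point of $A_\Pi$ in both senses, and transplant $\chi_\Pi$ to $B(x,r)$ by translation and scaling. By the absolute continuity just noted, the proportion of $B(x,r)$ that is not mapped into $A_\Pi$ tends to $0$ with $r$.

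Choose a compact $C\subseteq W$ with $|W\setminus\operatorname{int}C|<\tau$. Let $\eta\leq\tau$ be given by Corollary \ref{cor:repair} for $W$, $C$, $\Lambda=3(L+1)/\tau$, and $\tau$ in place of $\epsilon$. By Vitali's covering theorem there are finitely many disjoint closed balls $B_j\subseteq C$, with centers $x_j$, radii less than $\tau$, subspaces $\Pi_j$ and transplanted maps $\chi_j$, such that
$$\Big|W\setminus\bigcup_jB_j\Big|<2\tau,\qquad|B_j\setminus\chi_j^{-1}(A_{\Pi_j})|<\frac{\eta|B_j|}{|W|}.$$
Let $\chi$ equal $\chi_j$ on $B_j$ and the identity elsewhere. Let $E$ be the union of the sets $B_j\setminus\chi_j^{-1}(A_{\Pi_j})$ and the boundaries of the shells. Then $|E|<\eta$. By \eqref{eq:kernel} and the definition of $A_\Pi$, we have $\Lip(f\circ\chi)\leq L+2\tau$ on $W\setminus E$, and $\Lip(f\circ\chi)\leq\Lambda$ on $W$.

Apply Corollary \ref{cor:repair} to $f\circ\chi$ and $E$ to get $\phi$. Let $\theta=\chi\circ\phi$, let $G$ be the preimage under $\phi$ of the union of the cores, and let $D_j=B_j\cap(x_j+\Pi_j)$. Then $\theta$ is a $2\tau$-deformation, $\Lip(f\circ\theta)\leq L+3\tau$ on $W$, and $|W\setminus G|\leq3\tau+d\tau|W|$. For small $\tau$, this proves the first assertion.

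Now let $X$ be a finite-dimensional normed space. By \cite[3.1.16]{Fe}, there are countably many $C^1$ maps on $D_j$ such that, at a.e.\ point of $D_j$, the map $f|_{D_j}$ agrees to first order with one of them. At points of $A_{\Pi_j}$ the common derivative is injective. So $f$ maps a.e.\ point of each $D_j\cap A_{\Pi_j}$ into a set $\MM$ of the required kind. Since $\chi$ is an orthogonal projection on each core, $f\circ\chi$ maps a.e.\ point of the cores outside $E$ into $\MM$. By Corollary \ref{cor:repair}(c), $|W\setminus(f\circ\theta)^{-1}(\MM)|\leq4\tau+d\tau|W|$.
\end{proof}

\subsection{Projecting onto planes}
Let $V$ be a finite-dimensional normed space. Call $Z\subseteq V$ \emph{flat} if it is a finite union of pairwise disjoint compact sets, each contained in an affine plane of dimension at most $k$.

\begin{lemma}\label{lem:project}
There is a constant $C_V$ with the following property. Let $Z\subseteq V$ be flat, $W\subseteq\RR^d$ bounded and open, and $h\colon\RR^d\to V$ Lipschitz. Suppose that $|W\setminus h^{-1}(\MM)|<\eta$, with $\MM$ as in Lemma \ref{lem:collapse}. For each $t>0$ there are a $C_V$-Lipschitz map $P\colon V\to V$, a flat set $Z'\supseteq Z$, and a compact set $Y\subseteq V$ such that
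\begin{enumerate}[(a)]
\item $\|P-\id\|\leq t$, and $P=\id$ on $Z$;
\item $|W\setminus h^{-1}(Y)|<\eta$, and $P$ maps a neighborhood of $Y$ into $Z'$;
\item $\Lip(P\circ h)\leq(1+t)\Lip h$ a.e.\ in $h^{-1}(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix Euclidean coordinates on $V$; distances and projections in this proof refer to them. Let $\mu$ be the push-forward under $h$ of Lebesgue measure on $W$. By inner regularity, there are finitely many disjoint compact sets $Y_l\subseteq V\setminus Z$, each contained in one of the submanifolds that make up $\MM$, with $\mu(V\setminus(Z\cup\bigcup Y_l))<\eta$.

Let $\gamma>0$. For every $\rho>0$, averaging over translations gives a cubical grid of mesh $\rho$ such that the open $\gamma\rho$-neighborhood of its hyperplanes has measure at most $2\gamma\mu(V)\dim V$. Fix $\gamma$ so small that deleting this neighborhood from the sets $Y_l$ preserves the strict inequality above.

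Call \emph{pieces} the non-empty intersections of what remains of each $Y_l$ with the cubes of the grid, together with the compact sets that make up $Z$. Let $Y$ be their union, and put $s=\gamma\rho/10$. To each piece $A$ assign an affine plane $\Pi_A$ of dimension at most $k$. If $A\subseteq Z$, take a plane containing $A$. Otherwise take the tangent plane, at a point of $A$, to the submanifold containing $A$. For small $\rho$, the pieces are at least $20s$ apart, and $A\subseteq N_s(\Pi_A)$ for each $A$.

Let $\pi_A$ be the orthogonal projection onto $\Pi_A$. Let $\zeta_A$ be an $s^{-1}$-Lipschitz cutoff, equal to $1$ on $N_s(A)$ and to $0$ off $N_{2s}(A)$. Define
$$P=\id+\sum_A\zeta_A(\pi_A-\id),\qquad Z'=\bigcup_A\pi_A\big(\overline{N_s(A)}\big).$$
On $N_{2s}(A)$ we have $|\pi_A-\id|\leq3s$. So $P$ is $4$-Lipschitz in the Euclidean metric, and the sets making up $Z'$ are disjoint. This gives (a) and (b) for small $\rho$.

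At a.e.\ $x\in h^{-1}(A)$, the range of $Dh(x)$ is tangent at $h(x)$ to the submanifold or plane that contains $A$. The angle between that tangent space and $\Pi_A$ tends to $0$ uniformly as $\rho\to0$. Since $P\circ h=\pi_A\circ h$ near $x$, (c) holds for small $\rho$.
\end{proof}

\subsection{The iteration}
We treat two cases together.
\begin{itemize}
\item In the \emph{metric case}, $X$ is any metric space. A subset is \emph{admissible} if it is a finite union of Lipschitz images of $[0,1]^k$.
\item In the \emph{linear case}, $X=V$ is a finite-dimensional normed space. A subset is \emph{admissible} if it is flat.
\end{itemize}
A \emph{stage} is a triple $(f,Z,U)$, where $f\colon\RR^d\to X$ is Lipschitz of rank at most $k$, $Z$ is admissible, and $U$ is a bounded open set containing the closure of $f^{-1}(X\setminus Z)$.

\begin{lemma}\label{lem:step}
Let $(f,Z,U)$ be a stage with $\Lip f\leq L$ on $U$, and let $\epsilon>0$. There is a stage $(f',Z',U')$ such that
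\begin{enumerate}[(a)]
\item $Z\subseteq Z'$, $\overline{U'}\subseteq U$ and $|U'|\leq\epsilon$;
\item $f'$ is uniformly $\epsilon$-close to $f$, and equals $f$ outside a compact subset of $U$;
\item $\Lip f'\leq L+\epsilon$ on $U$, and $\Lip f'\leq\epsilon$ on $U'$.
\end{enumerate}
In the metric case, $f'=f\circ\vartheta$ for an $\epsilon$-deformation $\vartheta$ of $U$.
\end{lemma}
\begin{proof}
We may assume that $U\neq\emptyset$. Let $W$ be a non-empty finite union of open balls that contains the closure of $f^{-1}(X\setminus Z)$ and has $\overline W\subseteq U$. Note that $|\partial W|=0$. Put $\Lambda=(2+C_V)(L+1)$, with $C_V=0$ in the metric case.

Let $t\in(0,1)$ be small, and let $\eta\leq t$ be given by Corollary \ref{cor:repair} for $U$, $\overline W$, $\Lambda$ and $t$. Apply Lemma \ref{lem:collapse} in $W$, with $\eta$ in place of $\epsilon$, and let $h=f\circ\theta$. Then $\Lip h\leq L+t$ on $U$. Outside $W$, the map $h$ equals $f$ and takes values in $Z$.

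In the metric case, put
$$F=h,\qquad Z'=Z\cup\bigcup_jf(D_j),\qquad E=\overline W\setminus G.$$
In the linear case, take $P$, $Z'$ and $Y$ from Lemma \ref{lem:project}, and put $F=P\circ h$. Let $E$ consist of $\overline W\setminus h^{-1}(Y)$ and the null subset of $\overline W\cap h^{-1}(Y)$ on which part (c) of that lemma fails.

In both cases $F=f$ off $W$, $|E|<\eta$, $\Lip F\leq\Lambda$ on $U$, and $\Lip F\leq(1+t)(L+t)$ on $U\setminus E$. Every point outside $E$ has a neighborhood that $F$ maps into $Z'$. So the closure $B$ of $F^{-1}(X\setminus Z')$ is a compact subset of $E$.

Apply Corollary \ref{cor:repair} to $F$ and $E$ to get $\phi$, and let $f'=F\circ\phi$. This map has rank at most $k$ by Lemma \ref{lem:rank}. The compact set $\phi^{-1}(B)\subseteq U$ contains $(f')^{-1}(X\setminus Z')$ and has measure less than $2t$. Also, $\Lip f'\leq t$ near this set. Let $U'$ be a sufficiently small neighborhood of it. All the conclusions hold for small $t$, with $\vartheta=\theta\circ\phi$ in the metric case.
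\end{proof}

\begin{proposition}\label{prop:limit}
Let $f_0\colon\RR^d\to X$ be $L$-Lipschitz, of rank at most $k$, and constant outside a ball. Let $t>0$. There is an $(L+t)$-Lipschitz map $g\colon\RR^d\to X$, uniformly $t$-close to $f_0$ and equal to it outside a ball, with the following property. There are non-empty admissible sets $Z_1\subseteq Z_2\subseteq\cdots$ and bounded open sets $U_i$, with $\overline{U_{i+1}}\subseteq U_i$ and $|U_i|\to0$, such that
\begin{equation}\label{eq:limit}
g(\RR^d\setminus U_i)\subseteq Z_i,\qquad\Lip g\leq2^{-i}t\ \text{ on }U_i\qquad(i\geq1).
\end{equation}
In the metric case, $g=f_0\circ\Theta$ for a continuous map $\Theta$ of $\RR^d$ with $|\Theta-\id|\leq t$.
\end{proposition}
\begin{proof}
We have a stage $(f_0,Z_0,U_0)$ in which $Z_0$ is a point and $U_0$ is a ball. Apply Lemma \ref{lem:step} repeatedly, with decreasing parameters $\epsilon_i\leq2^{-i-1}t$, to get stages $(f_i,Z_i,U_i)$.

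For $i\geq1$ we have $\Lip f_i\leq\epsilon_i$ on $U_i$. Using this bound in the next application gives $\Lip f_{i+1}\leq2\epsilon_i$ on $U_i$, while $f_{i+1}=f_i$ near $\RR^d\setminus U_i$. By induction, $\Lip f_j\leq2\epsilon_i$ on $U_i$ for all $j\geq i\geq1$, and every $f_j$ is $(L+t)$-Lipschitz.

In the linear case the maps $f_j$ converge uniformly, by completeness. In the metric case $f_j=f_0\circ\Theta_j$, where $\Theta_j=\vartheta_1\circ\dots\circ\vartheta_j$. Since $\Theta_j$ is Lipschitz, we can choose $\epsilon_{j+1}$ so small that $|\Theta_{j+1}-\Theta_j|\leq2^{-j-1}t$. Then the maps $\Theta_j$ converge uniformly to a map $\Theta$ as required, and the maps $f_j$ converge too.

The limit $g$ equals $f_i$ off $U_i$. The Lipschitz bounds pass to the limit on segments, which gives \eqref{eq:limit}.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:C1}}\label{sec:proofs}

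We first pass from $Q_0$ to $\RR^d$. Fix $t\in(0,1/2)$, and take the center of $Q_0$ as the origin. Let $R$ be the composition of three maps, in this order: the radial map that sends radius $s$ to radius $\min\{s,(2\sqrt d-s)^+\}$, the nearest point projection onto $Q_0$, and multiplication by $1-2t$. Then $R\colon\RR^d\to\operatorname{int}Q_0$ is $(1-2t)$-Lipschitz, is constant outside a ball, and moves points of $Q_0$ by at most $t\sqrt d$.

If $f$ is $1$-Lipschitz of rank at most $k$ on $Q_0$, then by Lemma \ref{lem:rank} we may apply Proposition \ref{prop:limit} to
$$f_0=f\circ R,\qquad L=1-2t.$$

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:unrect}, (b) implies (c). By the same lemma and Theorem \ref{thm:EH}, the approximating maps in (c) have zero mapping content. Their images and that of $f$ lie in a separable subset of $X$, which embeds isometrically in $\ell^\infty$. So (c) implies (a), by the second half of Theorem \ref{thm:DS}.

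Assume (a), so that $f$ has rank at most $k=n-1$. Apply the metric case of Proposition \ref{prop:limit} to $f_0$, with target $Y=f_0(\RR^d)$. Since $\Theta$ is onto, $g(\RR^d)=Y$. On $Q_0$ we have $g=f\circ\phi$, where $\phi=R\circ\Theta$ satisfies $|\phi-\id|\leq t(1+\sqrt d)$. It remains to factor $g$.

Let $\rho_i$ be the pseudometric on $Y$ obtained by collapsing $Z_i$ to a point:
$$\rho_i(y,y')=\min\{d_X(y,y'),\ \dist(y,Z_i)+\dist(y',Z_i)\}.$$
We claim that
$$\rho_i(g(x),g(x'))\leq2^{-i}t|x-x'|.$$
If the segment $[x,x']$ lies in $U_i$, this is immediate from \eqref{eq:limit}. Otherwise, apply \eqref{eq:limit} between each endpoint and the nearest point of the segment outside $U_i$. Consequently
$$\rho=d_X+\sum_{i\geq1}\rho_i$$
is a finite metric on $Y$, and $g\colon\RR^d\to(Y,\rho)$ is $1$-Lipschitz.

Let $T$ be the set $Y$ with the length metric $d_T$ induced by $\rho$. A Lipschitz map from a convex set into $(Y,\rho)$ is Lipschitz into $T$, with the same constant. So $g\colon\RR^d\to T$ is $1$-Lipschitz. The space $T$ is the image of a closed ball, hence compact, and hence geodesic. The inclusion $T\to X$ is $1$-Lipschitz. We have now factored $g$ through $T$ by $1$-Lipschitz maps.

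On $Z_i$ we have $\rho_j=0$ for $j\geq i$, and so $\rho\leq i\,d_X$. Thus $Z_i$ is a finite union of Lipschitz images of $[0,1]^k$ in $T$ as well. We finish by showing that $T_\infty=T\setminus\bigcup Z_i$ is purely $1$-unrectifiable.

Since $T$ is compact and geodesic, Lipschitz maps from subsets of $\RR$ into $T$ extend to intervals. So let $\gamma\colon[0,\ell]\to T$ be $1$-Lipschitz, and let $A=\gamma^{-1}(T_\infty)$. We must show that $\HH^1(\gamma(A))=0$.

Fix $s\in A$ and $i\geq1$. For $y$ near $\gamma(s)$ and $j\leq i$, we have $\rho_j(\gamma(s),y)=d_X(\gamma(s),y)$. The speed of $\gamma$ at $s$ with respect to $d_X$ is therefore at most $1/i$. As $i$ is arbitrary, this speed vanishes on $A$. So does the speed with respect to $\rho^{(i)}=d_X+\rho_1+\dots+\rho_i$, because $\rho^{(i)}\leq(i+1)d_X$. But $\gamma$ is $1$-Lipschitz for $\rho^{(i)}$, so integrating the speed gives
$$\rho^{(i)}(\gamma(a),\gamma(b))\leq|[a,b]\setminus A|.$$
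Letting $i\to\infty$ and summing over partitions, we get $d_T(\gamma(a),\gamma(b))\leq|[a,b]\setminus A|$. In other words, $\gamma$ is a $1$-Lipschitz function of $u(s)=|[0,s]\setminus A|$. Since $u'=0$ a.e.\ in $A$, we conclude that $\HH^1(\gamma(A))\leq|u(A)|=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quant}]
Combine Theorem \ref{thm:DS}, applied with $\epsilon/2$, and Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C1}]
If $V=\ell^\infty$, the coordinate functions of $f$ form a totally bounded subset of $C(Q_0)$. Choose a finite $t$-net among them, and replace each coordinate by a nearby member of the net. This composes $f$ with a linear map of norm one and finite rank, and moves $f$ by at most $t$. So we may assume that $\dim V<\infty$.

Apply the linear case of Proposition \ref{prop:limit} to $f_0$. The set $S=\bigcap U_i=\bigcap\overline{U_i}$ is compact and null. A compact connected subset of $\RR^d\setminus S$ misses some $U_i$. By \eqref{eq:limit} its image is a connected subset of the flat set $Z_i$, and so lies in a plane of dimension at most $k$. Hence the images of any $k+2$ points of one component of $\RR^d\setminus S$ are affinely dependent. It follows that $g$ maps each component into a plane of dimension at most $k$.

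Choose a $t$-Lipschitz $C^\infty$ function $\sigma\colon\RR^d\to[0,t]$ whose zero set is exactly $S$. Let $\kappa$ be a smooth probability density supported in the unit ball, and put
$$\tilde g(x)=\int g(x+\sigma(x)z)\,\kappa(z)\,dz.$$
This map has Lipschitz constant at most $(1+t)(1-t)\leq1$, is $t$-close to $g$, and is $C^\infty$ off $S$. Since $\sigma\leq t\dist(\cdot,S)$, the average at a point $x\notin S$ involves only the component of $x$. So $\tilde g$ also maps each component of $\RR^d\setminus S$ into a plane of dimension at most $k$.

By \eqref{eq:limit}, for every $x\in S$ and every $i$ there is a ball about $x$ on which $\tilde g$ is $2^{1-i}t$-Lipschitz. Thus $\tilde g$ is differentiable at $x$ with $D\tilde g(x)=0$, and $D\tilde g$ is continuous at $x$. Therefore $\tilde g$ is a Kaufman map of type $k$. It is within $t(2+\sqrt d)$ of $f$ on $Q_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:homotopy}]
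Embed the manifold in $\RR^N$, and view $S^d$ as $\RR^d\cup\{\infty\}$. Precompose the given map with a smooth self-map of $S^d$ of degree one that is constant near $\infty$. By Lemma \ref{lem:rank}, applied in charts, this gives a map $f_0$ as in Proposition \ref{prop:limit}. The preceding proof yields a $C^1$ map $\tilde g$ of rank at most $k$ that is constant near $\infty$ and arbitrarily close to $f_0$. Compose $\tilde g$ with the nearest point projection onto the manifold.
\end{proof}

\section{Proof of Proposition \ref{prop:sharp}}\label{sec:example}

Let $n\geq3$, $d\geq n+1$ and $I=[0,1]$. Divide $I^n$ into cubes $J_1,\dots,J_{N^n}$ of side $1/N$, and let $J$ be the $(n-1)$-skeleton of this grid. It is simply connected. For large $N$ we can place $N^n$ disjoint closed cubes $K_i$ of side $1/N$, parallel to the axes, in the interior of $Q_0$. Let $K$ be $Q_0$ with their interiors removed. The maps in the first two steps are piecewise linear, and ``face'' means face of dimension $n-1$.

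\emph{Step 1: boundary values.} Choose $2n$ disjoint $(n-1)$-cubes in $\partial Q_0$, and identify them by similarities with the faces of $I^n$. We call them the \emph{marked copies} of those faces. Join them by arcs to form a contractible polyhedron $C\subseteq\partial Q_0$. Let $\beta\colon\partial Q_0\to\partial I^n$ be a retraction onto $C$, followed by a map $C\to\partial I^n$ that extends the identifications. Scaling by $1/N$ gives sets $C_i\subseteq\partial K_i$ and maps $\beta_i\colon\partial K_i\to\partial J_i$.

\emph{Step 2: bands.} Each face $F$ of the grid now has two marked copies in $\partial K$. If $F=J_i\cap J_j$, they lie in $C_i$ and $C_j$. If $F\subseteq J_i\cap\partial I^n$, one lies in $C_i$ and the other is a subcube of a marked cube of $C$.

Join the two copies by an embedded band $b_F\colon F\times I\to K$ that restricts to the markings at its ends. We require the sets $b_F(F\times(0,1))$ to be disjoint and to lie in the interior of $K$. To construct the bands, shrink each marked copy toward its center while moving it off $\partial K$, and then thicken disjoint arcs that join the centers in pairs. The normal spaces of the arcs have dimension $d-1>\dim F$, so the cross-section can be turned to match the two markings.

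Let $\Sigma$ be the union of $\partial K$ and the bands. Define $f\colon\Sigma\to J$ by $\beta$, by the maps $\beta_i$, and by $f(b_F(x,s))=x$. This map factors through a retraction of $\Sigma$ onto the union of $C$, the sets $C_i$, and the bands. That union is homotopy equivalent to a graph. As $J$ is simply connected, $f$ is null-homotopic. It therefore extends to a piecewise linear map $f\colon K\to J$.

\emph{Step 3: iteration.} Fill each hole $K_i$ with a copy of this construction, scaled by $1/N$ in both domain and target and mapping into $J_i$. Continue in the same way indefinitely. The boundary values match and the Lipschitz constant does not change, so in the limit we get a Lipschitz map $f\colon Q_0\to I^n$. To each grid cube $J_w$ of side $N^{-j}$ there corresponds a cube $K_w\subseteq Q_0$ of the same side length, with $f(K_w)\subseteq J_w$.

Off a Cantor set of measure zero, $f$ maps locally into $(n-1)$-dimensional polyhedra. So it has rank at most $n-1$, and $\HH^{n,m}_\infty(f,Q_0)=0$ by Theorem \ref{thm:EH}.

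\emph{Step 4: no factorization.} Suppose that $f=h\circ q$ is a Lipschitz factorization through a purely $n$-unrectifiable space $T$. Let $b$ be a band of any generation. By Lemmas \ref{lem:unrect} and \ref{lem:rank}, $\md(q\circ b)$ has non-trivial kernel a.e. Since $h(q(b(x,s)))=x$, this kernel must be the $s$-axis. Hence $q(b(x,s))$ does not depend on $s$.

We claim that if two grid cubes $J_w$ and $J_{w'}$ of the same size share a face, then $q$ takes equal values at corresponding points of the marked copies of that face in $K_w$ and $K_{w'}$. If the cubes have the same parent, the copies are joined by a band. Otherwise each is joined by a band to part of a marked copy of the common face of the two parents, and the claim follows by induction. In particular, $q(K_w)\cap q(K_{w'})\neq\emptyset$.

For each $y\in I^n$, choose a nested sequence of grid cubes $J_w$ containing $y$, and let $x_y$ be the common point of the corresponding cubes $K_w$. Then $h(q(x_y))=y$. If $|y-y'|\leq N^{-j}$, the chosen cubes of side $N^{-j}$ are joined by a chain of at most $2n+1$ cubes of that size, in which consecutive cubes share a face. The corresponding sets $q(K_w)$ form a chain and have diameter $O(N^{-j})$. So $y\mapsto q(x_y)$ is a Lipschitz map $I^n\to T$. Its image has positive $\HH^n$-measure, because $h$ maps it onto $I^n$. This is a contradiction. \qed

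\end{document}
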